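# Hyperbolic complete intersections of low degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a projective variety of dimension $n$ whose uniruled subvarieties have dimension at most $m$, almost every hypersurface section of degree at least $\max(2m,n/3)$ is Kobayashi hyperbolic. From degree $\max(2m,\sqrt{n/2})$ on, elliptic curves are the only obstruction.

---

Cutting by generic hypersurfaces pushes a projective variety $M$ towards hyperbolicity. For smooth $M$ and large degrees, Brotbek and Darondeau [BD] showed that $\dim M/2$ hypersurfaces make the cotangent bundle ample (see also Xie [Xie]). Brotbek [Bro] then proved that one hypersurface suffices for Kobayashi hyperbolicity. Lang's conjecture [Lan] suggests that large degrees are needed only to get rid of rational curves and abelian varieties. We confirm this for almost all equations, down to degrees of order $\sqrt{\dim M}$.

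**Main result.** *Let $M\subset\mathbb P^N$ be a complex projective variety of dimension $n$. Let $m$ be the largest dimension of a uniruled subvariety of $M$, with $m=0$ if there is none. Let $X$ be cut out in $M$ by hypersurfaces of degrees $d_1,\dots,d_c$ with $\sum(d_i+1)>2m$. For almost every choice of the hypersurfaces:*

1. *if $3\sum d_i\ge n$, then $X$ is Kobayashi hyperbolic;*
2. *if $\sum(2d_i^2+2)\ge n$, then $X$ is Kobayashi hyperbolic if and only if it contains no elliptic curve.*

Here $M$ may be singular, and an elliptic curve is a curve of geometric genus one.

Since $m\le n$, almost every hypersurface section of degree $d\ge2n$ of *any* projective $n$-fold is hyperbolic. Without rational curves, degree $n/3$ is enough, and so are $n/3$ hyperplanes. By the second assertion, $X$ is hyperbolic as soon as all its subvarieties are of general type, which is Lang's conjecture for these varieties.

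The bound $\sum(d_i+1)>2m$ is sharp, as plane cubics in $M=\mathbb P^n$ show. So is the bound $3\sum d_i\ge n$. Indeed, let $M=E\times S$ in its Segre embedding, with $E$ a smooth plane cubic and $S$ without rational curves. If $\dim S\ge3\sum d_i$, every $X$ contains a curve $E\times\{y\}$.

A *Brody curve* is a nonconstant entire curve with bounded Fubini–Study derivative. By Brody's theorem, a projective variety is hyperbolic if and only if it contains none. Let $\mathbb C^s$ be the space of tuples of forms of degrees $d_1,\dots,d_c$, and let $X_b\subset M$ be the zero set of $b\in\mathbb C^s$. The main result follows from the next statement.

**Theorem 0.1.** *For $b$ outside a subset of $\mathbb C^s$ of real Hausdorff codimension at least two, the following hold.*

1. *If $3\sum d_i\ge n$, every Brody curve of $X_b$ lies in a uniruled subvariety of $M$.*
2. *If $\sum(2d_i^2+2)\ge n$, every Brody curve of $X_b$ lies in a uniruled subvariety of $M$, or in a subvariety of $X_b$ covered by elliptic curves.*
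3. *If $\sum(d_i+1)>2m$, no Brody curve of $X_b$ lies in a uniruled subvariety of $M$.*

The theorem has three limitations. We do not prove that the exceptional parameters lie in a proper algebraic subset. When $X_b$ is not hyperbolic, we locate only its Brody curves, not all its entire curves. Finally, we need a lower bound on the degrees in terms of $n$. Removing it would amount to proving Lang's conjecture in full, as one sees by replacing $E$ above with an arbitrary variety.

The closest earlier result is due to Guo, Hou and Xie [GHX1]. They proved that for large $n$, almost every hypersurface of degree $d\ge2n-2$ in $\mathbb P^n$ is hyperbolic. For projective space this is optimal, and better by two than our bound. We owe to them the idea that a measure on the space of equations can replace a smooth family of entire curves. They construct first order variations, at a small positive cost, in most directions. Here we need variations of all orders and at no cost, because we bend and break with them.

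The same authors proved the Green–Griffiths–Lang conjecture for surfaces [GHX2]. For Zariski general hypersurfaces in $\mathbb P^n$, see Siu [Siu], Brotbek [Bro], and the bound $O(n^4)$ of Bérczi and Kirwan [BK]. The count behind assertion 3 goes back to Clemens, Ein [Ein] and Voisin [Voi].

Several tools are borrowed. Our heights are those of globally valued fields [BH] and adelic curves [CM]. Lemma 2.2 adapts the algebraicity argument of Bost [Bos] and Bogomolov–McQuillan [BM], and rests on a theorem of Campana and Păun [CP]. Proposition 3.1 is a form of Demailly's theorem on jet differentials [Dem] (see also [Cad]). The parameters are selected in the spirit of Yomdin's quantitative Sard theorem [Yom].

## 1. Outline of the proof of Theorem 0.1

### 1.1. The algebraic model

Suppose that a fixed curve maps to the general $X_b$. If it imposes at least $n$ conditions on the equations, its deformations in $M$ are so numerous that some of them fix a point. Bend and break then produces rational curves. We imitate this argument for a Brody curve $f$, which has no reason to vary continuously with $b$.

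### 1.2. Heights

We replace $f$ by a differential field $F$ in which vector bundles have degrees. A deformation becomes a derivation that annihilates the positive part of $\Omega_F$. The goal, Theorem 2.3, is to find such derivations moving $b$ in every direction.

### 1.3. The foliation

Unless $f$ lies in a uniruled subvariety, positive differential forms satisfy linear differential equations along $f$ (Sect. 2.3). They are therefore conormal to an algebraic foliation tangent to $f$. So it is enough to move the *leaf* containing $f$.

### 1.4. Moving the leaf

Along the disc of radius $R$, this leaf is extremely close to an algebraic variety of degree $R^{O(1)}$. For almost every $b$, that variety moves with $b$ at speed $R^{O(1)}$ (Sect. 2.5). This is negligible compared with the exponential of the characteristic function. A maximum principle and the Hahn–Banach theorem turn these approximate motions into an exact height (Sect. 2.6).

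## 2. Brody curves in almost every complete intersection

Fix a countable algebraically closed field $k\subset\mathbb C$ over which $M$ is defined. Derivations and differentials are taken over $k$.

### 2.1. Heights and slopes

Let $F\supset k$ be a field. A *model* of $F$ is a smooth projective $k$-variety $Z$ with an embedding $k(Z)\subset F$. A *height* on $F$ is a family of homomorphisms $\deg\colon\operatorname{Pic}Z\to\mathbb R$, compatible with pullback and nonnegative on effective divisors. On each model it is the intersection with a movable class $\alpha_Z$. An effective divisor of degree zero is *null*, and its complement is an *open model*. Degrees make sense on open models.

A *bundle* is a vector bundle on an open model, taken up to pullback. We identify it with its fibre over $F$. Every $F$-subspace becomes a subbundle on a higher model, so subspaces and quotients of bundles are bundles. A vector or a linear map is *regular* if it extends to some open model. A regular bijection does not lower the degree. If it preserves the degree, its inverse is regular.

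Let $v$ be a vector of a bundle $E$ defined on a projective model. The line $[1:v]$ defines a morphism from some model to the bundle of lines in $\mathcal O\oplus E$. The pullback of the divisor at infinity is the *polar divisor* of $v$. It is null if and only if $v$ is regular.

An element of $F$ is *small* if it is regular. Small elements form a subfield $F_0$, algebraically closed in $F$. A subspace of a trivial bundle has degree at most $0$, with equality if and only if it is defined over $F_0$.

Bundles have Harder–Narasimhan filtrations, by the usual argument. Moreover
$$\mu_{\max}(E\otimes E')=\mu_{\max}(E)+\mu_{\max}(E').$$
Indeed, any subspace is a subbundle on some model $Z$, and the formula holds for the movable class $\alpha_Z$ [GKP, Thm. 4.2].

Let $E^{>t}$ be the largest subspace with $\mu_{\min}>t$. Regular maps preserve these subspaces. Put
$$\Omega_F^{>t}=\bigcup_Z\Omega_Z^{>t}\subset\Omega_F .$$

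**Lemma 2.1.** *Let $t\le0$. Let $\mathcal T$ be the space of derivations of $F$ annihilating $\Omega_F^{>t}$, and let $I_Z$ be its image in $T_Z$. Then $\mathcal T$ is closed under brackets, and $\mu_{\min}(I_Z)\ge-t$.*

*Proof.* Choose $Z'\to Z$ on which $\Omega_Z^{>t}$ is a subbundle. The exterior derivative induces a regular linear map
$$\Omega_Z^{>t}\to\Lambda^2(\Omega_{Z'}/\Omega_{Z'}^{>t}).$$
The target has $\mu_{\max}\le2t\le t$, so the map vanishes. This proves the first claim.

For $Z'$ large, $\Omega_Z\cap\Omega_F^{>t}=\Omega_Z\cap\Omega_{Z'}^{>t}$. Then $I_Z$ is a regular image of $(\Omega_{Z'}/\Omega_{Z'}^{>t})^*$, which proves the second. ∎

### 2.2. Positive derivations and rational curves

**Lemma 2.2.** *Let $Y$ be a model and $b$ a finite family of small elements of $k(Y)$. If $\Omega_Y\not\subset\Omega_F^{>-\eta}$ for some $\eta>0$, then $Y$ is covered by rational curves on which $b$ is constant.*

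*Proof.* Apply Lemma 2.1 with $t=-\eta$, and put $q=\dim I_Y\ge1$. Let $F^{\mathcal T}$ be the subfield killed by $\mathcal T$. It contains $b$, because $db$ is regular.

Embed $Y$ in a projective space. Let $x$ be a vector representing its tautological point, and let $h=\deg\mathcal O(1)$. In the $e$-th symmetric power define $W_0=Fx^e$ and $W_{j+1}=W_j+\mathcal TW_j$. Let $r_j=\dim W_j/W_{j-1}$.

The class of $\theta_1\cdots\theta_jx^e$ modulo $W_{j-1}$ is multilinear and symmetric in the $\theta_i\in\mathcal T$. It vanishes if $\theta_j$ kills $k(Y)$. Thus $r_j\le\dim S^jI_Y$.

On a large model $Z$, the second fundamental form is a regular surjection $I_Z\otimes W_j/W_{j-1}\to W_{j+1}/W_j$. Hence $W_j/W_{j-1}$ has $\mu_{\min}\ge j\eta-eh$. The space $W=\bigcup W_j$ has degree at most $0$, so $\sum r_j(j\eta-eh)\le0$. Therefore
$$\dim W\le2\sum_{j\le2eh/\eta}r_j=O(e^q).$$
Being stable under $\mathcal T$, the space $W$ is defined over $F^{\mathcal T}$. So $k(Y)$ has transcendence degree at most $q$ over $F^{\mathcal T}$, and hence exactly $q$.

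Choose a finitely generated field $C\subset F^{\mathcal T}$ containing $b$, over which this degree is still $q$. We may take $C$ algebraically closed in the compositum $C\,k(Y)$. For every model $Z'$ with function field $C\,k(Y)$, the space $I_{Z'}$ consists of all derivations over $C$, and $\deg I_{Z'}\ge q\eta$.

By toroidalization [AK, Thm. 2.1], the extension $C\subset C\,k(Y)$ is realized by a morphism of models $\pi\colon Z\to Z_0$ that is log smooth for normal crossing divisors $B\subset Z_0$ and $\pi^{-1}B$. The vertical vector fields then form a subbundle $\mathcal G$ of $T_Z(-\log\pi^{-1}B)$. We claim that $\deg\mathcal G\ge q\eta$.

Cover $Z$ by finitely many charts, with equations $x_i$ for the components of $\pi^{-1}B$ and $\sigma\in C$ for $B$. Fix $\nu\geq 1$. Choose a birational model $Z'\to Z$ on which all the functions $x_i^a/\sigma^j$, $0\le j\le a\le\nu$, are morphisms to $\mathbb P^1$.

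Let $v$ be the valuation of a prime divisor on a higher model, and let $\theta\in I_{Z'}$ be regular at $v$. Since $0\le v(x_i)\le v(\sigma)$, Dirichlet's theorem gives $a\ge1$ and $j$ with $|v(x_i^a/\sigma^j)|\le v(\sigma)/\nu$. The function $x_i^a/\sigma^j$, or its inverse, is regular at the centre of $v$, and so is its $\theta$-derivative. As $\theta\sigma=0$, we get
$$v(\theta x_i/x_i)\ge-v(\sigma)/\nu .$$
Thus $\deg I_{Z'}\le\deg\mathcal G+\frac q\nu\deg\pi^*B$. Letting $\nu\to\infty$ proves the claim.

The maximal destabilizing subsheaf of $\mathcal G$ is therefore a foliation of positive minimal slope for the movable class $\alpha_Z$. By [CP, Thm. 1.1], the leaves of such a foliation are algebraic and rationally connected. General fibres of $\pi$ map birationally onto their images in $Y$, and $b$ is constant on them. ∎

### 2.3. The deformation theorem

Let $b\in\mathbb C^s$ have algebraically independent coordinates over $k$. Let $f=[x_0:\dots:x_N]$, with $x_0=1$, be a Brody curve that is not a rational map. Consider the field of meromorphic functions
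$$K=k(b,x,x',x'',\dots),\qquad\partial=d/dz .$$
Let $H$ be the hyperplane class at the point $x$. Let $Y_b$ be the Zariski closure of $f(\mathbb C)$ over the algebraic closure of $k(b)$. We assume:

$(\ast)$ *either $Y_b$ is not uniruled, or $K$ has finite transcendence degree.*

A derivation of a field with a height is called *regular* if its image in every $T_Z$ is regular. It then annihilates $\Omega_F^{>0}$.

**Theorem 2.3.** *There is a set $\mathcal E\subset\mathbb C^s$ of Hausdorff dimension at most $2s-2$ with the following property. For $b\notin\mathcal E$ and $f$ as above, there is a field $F\supset K$ with a height and derivations $\partial,\delta_1,\dots,\delta_s$ such that:*

- *$\deg H=1$;*
- *$\partial$ extends $d/dz$ and is regular, and its constants are small;*
- *$\delta_i$ extends $\partial/\partial b_i$ on $k(b)$ and annihilates $\Omega_F^{>0}$.*

The proof ends in Sect. 2.6. The Lie derivative makes $\Omega_F$ a module over the principal ideal domain $F[\partial]$. We shall use that the tensor product over $F$ of a free module with any module is free.

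**Proposition 2.4.** *Let $F$ be a differentially algebraic extension of $K$, with a height for which $\partial$ is regular and $b$ is small. Then every element of $\Omega_F^{>0}$ is torsion.*

*Proof.* Let $r$ be the rank of $\Omega_F$. We may assume $r>0$, so that $Y_b$ is not uniruled. Let $Y$ be a model of $k(b,x)$. Then $\Omega_Y$ generates a submodule of rank $r$.

Suppose that a subspace $E$ of some cotangent bundle has $\mu_{\min}(E)=\eta>0$ and contains a nontorsion element. Fix $\varepsilon<\eta/r$. By Lemma 2.2, there is a model $Z$ such that $E'=\Omega_Z^{>-\varepsilon}$ contains $\Omega_Y$ and $E$.

Embed $Z$ in a projective space, and put $h=\deg\mathcal O(1)$. Let $E_j\subset E'_j\subset\mathcal G_j$ be spanned by the derivatives of order at most $j$ of $E$, $E'$ and $\Omega_Z$. Give $\mathcal G_j$ the bundle structure of Proposition 3.1.

The operator $\partial^i$ induces a regular linear surjection $E\to E_i/E_{i-1}$, for the structure induced by $\mathcal G_j$. The same holds for $E'$ and $\Omega_Z$. Thus $E_j$, $E'_j$ and $\mathcal G_j$ have minimal slopes at least $\eta$, $-\varepsilon$ and $-2h$ respectively. Moreover
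$$\dim E_j\ge j,\qquad rj\le\dim E'_j\le\dim\mathcal G_j\le rj+O(1).$$
Hence $\deg\mathcal G_j\ge(\eta-r\varepsilon)j-O(1)$. This contradicts Proposition 3.1. ∎

### 2.4. The foliation and its transverse jets

Let $\mathcal N\subset\Omega_K$ be the torsion submodule of the kernel of contraction with $\partial$. Since $\Omega_K$ is finitely generated, $\mathcal N$ is finite dimensional over $K$. It contains the $db_i$.

Put $\bar\Omega=\Omega_K/\mathcal N$. The kernel $\bar\Omega_0\subset\bar\Omega$ of contraction with $\partial$ is a free module, of codimension one over $K$. So $\Lambda^2\bar\Omega$ is torsion free. The map $d\colon\mathcal N\to\Lambda^2\bar\Omega$ is $K[\partial]$-linear, hence zero. Thus $\mathcal N$ is integrable.

Choose a smooth affine variety $V$ with $k(b,x)\subset k(V)\subset K$, on which $\mathcal N$ is the conormal bundle of a foliation, of rank $g\ge1$. After shrinking $V$, there are étale coordinates $(b,u,w)$, with $w=(w_1,\dots,w_g)$, and commuting vector fields $D_1,\dots,D_g$ that are tangent to the leaves and dual to $dw$. Embed $V$ as a closed subvariety of an affine space, with $b,u,w$ among the coordinates. The curve $f$ gives a meromorphic map $p\colon\mathbb C\to V$ tangent to the foliation.

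Extend $w$ to a family $(w_\nu)$ such that $(b,u,(w_\nu))$ is a transcendence basis of $K$. Let $D_\nu$ be the derivations of $K$ that annihilate $\mathcal N$ and are dual to the $dw_\nu$.

Let $\mathcal J$ be obtained from $K$ by freely adjoining derivatives for commuting derivations $\theta_1,\dots,\theta_s$, where $\theta_i=\partial/\partial b_i$ on $k(b)$. It is the polynomial ring over $K$ in the $\theta^Iu$ and $\theta^Iw_\nu$, $|I|\ge1$. Extend $\partial$ to $\mathcal J$ so that it commutes with the $\theta_i$. Elements of $\mathcal J$ are functions of a germ $P(t)$ lying over $b+t$, $t\in\mathbb C^s$.

Given such a germ in $V$, slide $P(t)$ along its leaf until $w$ returns to its value at $t=0$. Let $\xi_I\in\mathcal J$ denote the $t$-derivatives at $0$ of the resulting $u$-coordinates. Then
$$\mathcal A=K[\xi_I]\quad\text{is a polynomial ring, and}\quad\mathcal J=\mathcal A[\theta^Iw_\nu].$$
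Define commuting derivations $\delta_i$ of $\mathcal A$ by $\delta_i=\partial/\partial b_i$ on $k(b)$, $\delta_iw_\nu=0$ and $\delta^Iu=\xi_I$. Extend the $D_\nu$ so that they commute with the $\delta_i$. On $\mathcal A$ we have
$$\theta_i=\delta_i+\sum_\nu(\theta_iw_\nu)D_\nu,\qquad\partial=\sum_\nu(\partial w_\nu)D_\nu.\tag{1}$$
To check this, use a flow box with first integrals $y$. Each $\xi_I$ is a function of $w$ and of the $\theta^{I'}y$. The derivation $D_\nu$ is the partial derivative in $w_\nu$, the derivation $\delta_i$ shifts the $\theta^{I'}y$, and $\partial y=0$. So (1) is the chain rule.

By (1), the leafwise differential $d'a=\sum D_\nu a\otimes dw_\nu\in\mathcal A\otimes\bar\Omega$ commutes with $\partial$.

**Lemma 2.5.** *Every $\partial$-stable ideal of $\mathcal A$ is stable under the $D_\nu$.*

*Proof.* Give $\xi_I$ the weight $|I|$. Let $A$ be the finite dimensional space of elements of weight at most a given bound, and let $S$ be its intersection with the ideal. Then $d'$ induces a $K[\partial]$-linear map $S\to(A/S)\otimes\bar\Omega_0$. Its source is torsion and its target is free, so it vanishes. ∎

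### 2.5. Moving the leaf

Since $K$ is countable, we may translate $z$ so that no element of $K^\times$ has a zero or a pole at $0$.

Because $f$ is a Brody curve, every differential polynomial in $x$ defines a bounded holomorphic section of $f^*\mathcal O(\ell)$ for large $\ell$. Write the coordinates of $p$ as quotients $\sigma_i/\sigma_0$ of such sections. For a large integer $R$, put
$$\mathbb D_R^\circ=\{|z|<R:\ \|\sigma_0(z)\|>e^{-R^3}\},\qquad\rho=e^{-R^4}.$$
On $\mathbb D_R^\circ$ we have $|p|\le Ce^{R^3}$. Hence the plaque through $p(z)$ is a graph over a $w$-ball of radius $e^{-CR^3}$. From now on, constants $C$ are independent of $R$ and $z$.

**Proposition 2.6.** *There is a set $\mathcal E$ of Hausdorff dimension at most $2s-2$, independent of $f$, such that the following holds for $b\notin\mathcal E$. Let $j\ge1$, and let $\phi$ be a finite family in $K$ containing the coordinates of $p$. For all large $R$ there exist:*

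- *holomorphic functions $\tilde\xi_I$ on $\mathbb D_R^\circ$, for $|I|\le j$;*
- *for each $z\in\mathbb D_R^\circ$ at which $\phi$ is finite, a holomorphic germ $P_z(t)$ in $\operatorname{Spec}k[\phi]$ through $\phi(z)$, lying over $b+t$.*

*For $|I|\le j$ they satisfy*
$$|(\theta^I\phi_i)(P_z)|\le R^C(1+|\phi_i(z)|)^2,\qquad|\xi_I(P_z)-\tilde\xi_I(z)|\le\rho,\qquad|\tilde\xi_I'-\widetilde{\partial\xi_I}|\le\rho.\tag{2}$$
*Here $\tilde a$ is the function obtained from $a\in\mathcal A$ by substituting $\tilde\xi$ for $\xi$.*

*Proof.* Fix an integer $J$, large compared with $j$.

**Step 1: algebraic approximation.** Put $e=R^{7g}$. For each coordinate $p_i$, linear algebra over $k(V)$ gives a nonzero polynomial $Q_i(y;w,X)$, of degree at most $e$ in $(w,X)$, with the following property. The function $Q_i(y;w,p_i)$ vanishes to order $eR^6$ at $y$ along the leaf through $y\in V$. Indeed, there are about $e^{g+1}$ unknowns and $(eR^6)^g$ conditions. By Cramer's rule, we may take $Q_i$ to be a polynomial in $y$ of degree at most $R^C$.

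The point $y=p(0)$ is generic over $k$, so $Q_i(y;\cdot)\neq0$. For the following estimates, scale it so that its largest coefficient has modulus $1$.

A section of $f^*\mathcal O(\ell)$ of norm at most $1$, with a zero of order $\mu$ at the origin, has norm at most $e^{C\ell R^2}2^{-\mu}$ on $|z|\le R$. This is the Schwarz lemma on $|z|\le2R$. Apply it to the homogenized leafwise derivatives $D^\beta Q_i$ with $|\beta|\le eR^2$. On $\mathbb D_R^\circ$ we obtain
$$\log|D^\beta Q_i(p(z))|\le CeR^5-\tfrac12eR^6 .$$
By Taylor's formula and Cauchy's estimate, $\log|Q_i|\le-eR^5$ on the plaque of radius $\rho$ through $p(z)$.

If a polynomial $Q$ of degree at most $e$ has no zero within distance $\lambda$ of a point $\zeta_0$, then $|Q(\zeta)|\le|Q(\zeta_0)|(1+|\zeta-\zeta_0|/\lambda)^e$. Consequently, the $(w,p_i)$-projection of this plaque lies within $\rho^J$ of the hypersurface $Q_i(y;\cdot)=0$.

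**Step 2: the exceptional set.** Let $\pi_i(p,v)$ be the Taylor polynomial of order $J$ in $v\in\mathbb C^g$ of the $(w,p_i)$-coordinates of $\exp(\sum v_aD_a)p$. Let $\mathcal P_i$ be the set of polynomials in $(y,w)$ that Lemma 3.2 attaches to $\{Q_i,X,X-1\}$.

Take variables in the following order: $y$ (beginning with $b$), $p$, $v\in\mathbb C^g$, $\zeta\in\mathbb C^{g+1}$, and the remaining $\phi_i$. Consider these polynomials:

- equations for $y\in V$, $p\in V$, $\phi\in\operatorname{Spec}k[\phi]$ and $b(p)=b(y)$;
- the $Q_i(y;\zeta)$, and the $P(y,v)$ for $P\in\mathcal P_i$;
- $P$ and $P-1$, for every coordinate $P$ of $p$, $v$, $\phi$ or $\zeta-\pi_i(p,v)$.

Eliminate the variables one at a time by Lemma 3.2, down to $b$. The nonzero polynomials that remain define a hypersurface $\Delta_R\subset\mathbb C^s$ of degree at most $R^C$.

In a fixed ball, $\Delta_R$ is covered by $R^C\lambda^{2-2s}$ balls of radius $\lambda$. Consider the points $b$ such that, for every $A$, $\operatorname{dist}(b,\Delta_R)<R^{-A}$ for infinitely many $R$. They form a set of Hausdorff dimension at most $2s-2$. The hypersurfaces $\Delta_R$ depend only on algebraic data over $k$, for which there are countably many choices. Let $\mathcal E$ be the union of all these sets and of all hypersurfaces defined over $k$.

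For $b\notin\mathcal E$, the map $t\mapsto b+t$ is pure, in the sense of Lemma 3.2, on a ball of radius $R^{-C}$. Fix a pure lift $y(t)$ through $p(0)$. For each $z$, choose a further pure lift $p_z(t)$ through $p(z)$, and extend it to the variables $\phi$. This defines $P_z$.

Along a pure lift, each function $P$ of the third kind is constant or omits $0$ and $1$. Landau's inequality (6) and Cauchy's estimate therefore give the first bound in (2). Landau's inequality also gives the following for $|t|\le\rho^3$. If $|P|\le e^{CR^3}$ at one time, then $P$ varies by at most $\rho^{5/2}$. If $|P|\le\rho^{J-1}$ at one time, then $|P|\le2\rho^{J-1}$ throughout.

**Step 3: the moving plaque stays near the moving hypersurface.** Let $|t_1|\le\rho^3$ and $|v_1|\le\rho/2$. Using Lemma 3.2 on a ball centred at $t_1$, choose a pure lift $v(t)$ with $v(t_1)=v_1$. Then $|v(0)|\le\rho$.

By Step 1, there is a zero $\zeta$ of $Q_i(y(0);\cdot)$ within $\rho^{J-1}$ of $\pi_i(p(z),v(0))$. Lift it purely. At time $t_1$ it is a zero of $Q_i(y(t_1);\cdot)$, within $C\rho^{J-1}$ of $\pi_i(p_z(t_1),v_1)$.

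Write the plaque through $p_z(t)$ as a graph $\varphi^z(w,t)$ over $|w-w(z)|\le\rho/3$. We have shown that $(w,\varphi_i^z(w,t))$ lies within $\rho^{J-2}$ of the hypersurface $Q_i(y(t);\cdot)=0$, for all $|t|\le\rho^3$.

**Step 4: uniqueness of the motion.** Let $z,z'\in\mathbb D_R^\circ$ with $|z-z'|\le\rho^{3/2}$. By the covering bound above, the ball $|w-w(z)|\le\rho/4$ contains a ball $B$ of radius $\rho^2$ whose double avoids the zeros of all nonzero polynomials $P(y(0),\cdot)$, $P\in\bigcup\mathcal P_i$.

These polynomials have no zero in $B$ at any time $|t|\le\rho^3$. Otherwise a pure lift of that zero would give a zero in the double of $B$ at time $0$. The other members of $\bigcup\mathcal P_i$ remain identically zero.

By Lemma 3.2, the roots of $Q_i(y(t);w,\cdot)$ on $B\times\{|t|<\rho^3\}$ are thus at most $e$ holomorphic functions with disjoint graphs. Each is constant or omits $0$ and $1$. Now shrink this domain by a fixed factor.

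By Landau's inequality, a root of size at most $e^{CR^3}$ at one point has such a size everywhere. It is then $\rho^{-3}$-Lipschitz in $w$. So by Step 3, at each point, both $\varphi_i^z$ and $\varphi_i^{z'}$ lie within $\rho^{J-6}$ of some root.

Apply Harnack's inequality to the logarithm of the modulus of the difference of two such roots. If they are $2\rho^{J-6}$-close at one point, they are $\rho^{\kappa J}$-close everywhere, where $\kappa>0$ is independent of $J$. The domain is connected, and $\varphi^z=\varphi^{z'}$ at $t=0$. Hence
$$|\varphi_i^z-\varphi_i^{z'}|\le Ce\rho^{\kappa J}.$$
Plaques that are close at one point are close throughout. So, for $J$ large, the $t$-derivatives at $0$ of order at most $j$ of $\varphi^z$ and $\varphi^{z'}$ differ by at most $\rho^{10}$ on $|w-w(z)|\le\rho/4$.

**Step 5: patching.** The functions $\xi_I^z(z')=\partial_t^I\varphi_u^z(w(z'),0)$ are holomorphic near $z$. They solve the system $\xi_I'=\partial\xi_I$ exactly, and $\xi_I^z(z)=\xi_I(P_z)$.

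Patch them by a partition of unity at scale $\rho^2$, on the $\rho^2$-neighbourhood of $\mathbb D_R^\circ$. By Step 4, the $\bar\partial$ of the result is $O(\rho^8)$. Subtracting its Cauchy transform gives holomorphic functions $\tilde\xi_I$ that are locally within $\rho^7$ of the $\xi_I^z$. The last two bounds in (2) follow. ∎

### 2.6. Construction of the height

Let $\omega=\Delta\log\|x\|$, extended smoothly across the poles of $x$. It is a bounded nonnegative function. Let $U$ solve $\Delta U=-\omega$ on $|z|<R$, with zero boundary values. Then $0\le U\le CR^2$ and $|\nabla U|\le CR$. Since $f$ is not rational, $U(0)/\log R\to\infty$.

Apply Proposition 2.6 diagonally, with $j\to\infty$ and $\phi$ exhausting $K$. We get a sequence of radii $R$ and numbers $L$ with $\log R\le L=o(U(0))$. For any fixed $I$ and $\phi_i$, the bounds (2) eventually hold with $e^L$ in place of $R^C$. All inequalities below are meant on $\mathbb D_R^\circ$, for large $R$ in this sequence.

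A *gauge* is a function
$$\Lambda=CL-\log\bigl(|\phi|/\|x\|^\ell\bigr),\qquad C\ge1,$$
where $\phi\in K^\times$ and $|\phi|/\|x\|^\ell$ is bounded on $\mathbb C$. Sums of gauges are gauges, and $\Delta\Lambda=\ell\omega$ where $\Lambda$ is finite. By (2), every element of $\mathcal J$ is bounded at $P_z$ by $e^{\Lambda(z)}$ for some gauge. For $a\in\mathcal A$ and a suitable gauge,
$$|\tilde a|\le e^\Lambda,\qquad|a(P_z)-\tilde a(z)|\le\rho e^\Lambda,\qquad|\widetilde{\partial a}-\tilde a'|\le\rho e^\Lambda.\tag{3}$$

**The field.** Let $\mathfrak a$ be the set of $a\in\mathcal A$ such that $\log|\tilde a|\le\Lambda-\kappa U$ for some gauge $\Lambda$ and some $\kappa>0$. It is a radical ideal. It is proper, since $\Lambda(0)=O(L)=o(U(0))$.

It is also stable under $\partial$. Take $\Lambda$ large. Where $\Lambda\ge U$, the required bound for $\partial a$ follows from (3). At any other point $z$, the disc of radius $e^{-2\Lambda(z)}$ about $z$ lies in $\mathbb D_R^\circ$, and $\Lambda$ and $U$ vary by $O(1)$ on it. Cauchy's estimate and (3) then give the bound.

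Let $\mathfrak p_1$ be a minimal prime over $\mathfrak a$. It is stable under $\partial$, hence under the $D_\nu$ by Lemma 2.5. By minimality, any finitely many elements of $\mathfrak p_1$ are multiplied into $\mathfrak a$ by some element outside $\mathfrak p_1$. Put $F_1=\operatorname{Frac}(\mathcal A/\mathfrak p_1)$, and let $C_1$ be its field of $\partial$-constants.

Let $\mathfrak p$ be the kernel of the homomorphism
$$\mathcal A\to F_1[[t]],\qquad a\mapsto\sum_I\delta^Ia\ t^I/I!\,,$$
and put $F=\operatorname{Frac}(\mathcal A/\mathfrak p)$. The derivations $\partial$, $\delta_i$, $D_\nu$ act on $F$, which is differentially algebraic over $K$.

Order the monomials in $t$ by degree, then lexicographically. For $a\in F^\times$, let $\operatorname{in}(a)\in F_1^\times$ be the first nonzero coefficient of its series, extended multiplicatively to quotients. By (1), the Taylor series of $a$ for the $\theta_i$ is obtained from its series for the $\delta_i$ by applying
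$$\sum_\beta\frac{(w(t)-w)^\beta}{\beta!}D^\beta,\qquad w(t)=\sum_I\theta^Iw\ t^I/I!\,.\tag{4}$$
In particular, the two series have the same first term.

**The height.** For a model $Z$ of $F$, let $N_Z$ be the kernel of the map $\Omega_Z\to F\otimes\bar\Omega$ induced by $d'$. Call *marked* the polar divisors of:

- the vectors $\partial\in T_Z$;
- the linear forms $\delta_i|_{N_Z}$;
- the $\partial$-constants of $F$.

It suffices to find a height with $\deg H=1$ for which the marked divisors are null. Indeed, by Proposition 2.4, $\Omega_Z^{>0}$ then consists of torsion forms annihilated by $\partial$. Since $F\otimes\bar\Omega_0$ is free, $\Omega_Z^{>0}\subset N_Z$. The form $\delta_i$ is regular on $N_Z$, so it vanishes on $\Omega_Z^{>0}$. This gives Theorem 2.3.

In $\varinjlim\operatorname{Pic}(Z)_{\mathbb Q}$, consider the convex cone generated by the effective classes and by the negatives of the marked divisors. We claim that $H$ is an order unit for it.

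The elements of $F$ whose polar class is dominated by a multiple of $H$ form a field. If it contains $k(Z)$, then every class on $Z$ is so dominated. This field contains $b$ and $x$ and is stable under $\partial$, so it contains $K$. It also contains the $\xi_I$, by induction on $|I|$. Indeed $\delta_ia$ is the value of $\delta_i$ on the form $da-\sum D_\nu a\,dw_\nu\in N_Z$. This proves the claim.

By the Hahn–Banach theorem, the required height exists unless $-H$ lies in the cone. Suppose that it does. Then there are $\gamma\in F^\times$ and $\ell\ge1$ such that all the functions $\gamma x_l^\ell$ have poles only along finitely many marked divisors. We shall derive a contradiction.

For $x_l\ne0$, let $\mathcal O_l\subset\mathcal J$ be the $k[b]$-algebra generated by all the $\partial^j\theta^I(x_{l'}/x_l)$. Put $\gamma_1=\operatorname{in}(\gamma)$.

**Lemma 2.7.** *There is $e_l\in\mathcal A\setminus\mathfrak p_1$ such that, for every $\nu\ge1$, the element $e_l(\gamma_1x_l^\ell)^\nu$ is integral over $C_1[\mathcal O_l]$ in $\operatorname{Frac}(\mathcal J/\mathfrak p_1\mathcal J)$.*

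*Proof.* Let $c$ be one of the constants involved. The form $dc$ is torsion and annihilated by $\partial$, so $d'c=0$. Write the series of $c$ as $\alpha/\beta$, with $\alpha,\beta\in F_1[[t]]$ coprime. After a linear change of $t$ over $k$, we may take $\beta$ to be a Weierstrass polynomial. Since $\beta$ divides its derivatives by the $D$'s, these vanish. Thus $\alpha,\beta\in C_1[[t]]$. By (4), $\alpha/\beta$ is also the series of $c$ for the $\theta_i$. Let $\beta_0$ be the product of these denominators.

Put $\psi=\gamma x_l^\ell$ and $\psi_1=\gamma_1x_l^\ell$. Choose a model carrying $\psi$ and the marked divisors. Take an affine open subset on which $\psi^{\pm1}$ and all the marked vectors are defined. Its coordinate ring lies in the image of $\mathcal O_l[1/a]$, for some $a\in(\mathcal O_l\cap\mathcal A)\setminus\mathfrak p$. Let $e_l$ represent $\operatorname{in}(a)$. By (4), its class lies in the image of $\mathcal O_l$.

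Suppose that a valuation ring $O\supset C_1[\mathcal O_l]$ does not contain $e_l\psi_1^\nu$. Then $\psi_1\notin O$, and $e_l$ is a unit of $O[\psi_1]$. The residue field of $O[\psi_1]$ has a real non-archimedean absolute value with $|O|\le1$ and $|\psi_1|>1$. Complete this field.

Expand in Taylor series for $(\partial,\theta)$, with variables $(t_0,t)$. Elements of $\mathcal O_l$ become bounded holomorphic functions on the open unit polydisc, and $a$ becomes a nonzero function. We thus get meromorphic maps from the polydisc to our models. Their partial derivatives are given by $\partial$ and the $\theta_i$. Recall from (1) that $\theta_i=\delta_i$ on $N_Z$.

A meromorphic map to a projective variety is holomorphic in codimension one, and so are its derivatives. Hence $\beta_0^A\psi$ has no poles for large $A$, and it is holomorphic.

For the Gauss norm of radius $r<1$, differentiation has norm at most $1/r$. So the local equations of the marked divisors of the first two kinds have norm at least $r$. Those of the third kind have norm at least $|\beta_0|_r$. Thus $|\beta_0^A\psi|_r\le r^{-C}$.

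Letting $r\to1$, we see that all Taylor coefficients of $\beta_0^A\psi$ have absolute value at most $1$. Its first coefficient on $t_0=0$ is $\psi_1$ times an element of $C_1^\times$. Hence $|\psi_1|\le1$, a contradiction. ∎

**End of the proof of Theorem 2.3.** Choose a gauge $\Lambda_0$ with $\log|\tilde e_l|\le\Lambda_0$ for all $l$, and put
$$\Psi=\sum_l(\Lambda_0-\log|\tilde e_l|).$$
Then $\Delta\Psi=\ell_0\omega$ where $\Psi$ is finite, for some constant $\ell_0$. Fix $\nu>2\ell_0$.

Write the equations of integral dependence given by Lemma 2.7. They involve finitely many constants $c_j\in C_1$. Represent $\gamma_1$ and the $c_j$ by quotients of elements of $\mathcal A$. After clearing denominators, these equations and the equations $\partial c_j=0$ become identities in $\mathcal J$, modulo finitely many elements of $\mathfrak p_1$.

Let $h\in\mathcal A\setminus\mathfrak p_1$ be the product of the $e_l$, the numerator of $\gamma_1$, all the denominators, and an element that multiplies those finitely many elements into $\mathfrak a$. For a large gauge $\Lambda$, the function $\Lambda^*=\Lambda-\log|\tilde h|$ dominates all the gauges in use and $-\log\|\sigma_0\|$. It also dominates $\bigl|\log|\tilde a|\bigr|$ for each factor $a$ of $h$. For a large constant $A$, put
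$$W=\{U>A\Lambda^*\}.$$
This set is relatively compact in $\mathbb D_R^\circ$.

Evaluate our identities at $P_z$. This is legitimate for $z$ outside a discrete set, and the resulting inequalities extend by continuity. On $W$, the terms coming from $\mathfrak p_1$ and the errors in (3) are at most $e^{C\Lambda^*-\kappa U}\le e^{-L}$. If $|x_l(z)|$ is maximal, each fixed element of $\mathcal O_l$ is at most $e^{CL}$ at $P_z$, by (2) and the Brody property. So on $\overline W$ we have $|\tilde c_j'|\le1/R$ and
$$\Phi:=\log|\tilde\gamma_1|+\ell\log\|x\|-\frac\Psi\nu-C\sum_j\log(1+|\tilde c_j|^2)\le CL .$$
Moreover $\Delta\Phi\ge\omega/2-C'/R^2$ on $W$. Hence, for a small fixed $\kappa'>0$, the function
$$\Phi+C'|z|^2/R^2+\kappa'(U-A\Lambda^*)$$
is subharmonic on $W$. It is at most $C''L$ on $\partial W$, and therefore on $W$.

Since $\Phi\ge-C\Lambda^*$, it follows that $U\le C\Lambda^*$ on $W$. Outside $W$ such a bound holds by definition. This says that $h\in\mathfrak a\subset\mathfrak p_1$, a contradiction. ∎

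### 2.7. The conditions on the degrees

*Proof of Theorem 0.1.* Let $b\notin\mathcal E$, and let $f$ be a Brody curve in $X_b$.

If $Y_b$ is uniruled, assertions 1 and 2 hold for $f$. In that case, for assertion 3, replace $f$ by a rational curve of $X_b$ composed with the exponential. This is a Brody curve for which $K$ has finite transcendence degree. So we may always assume $(\ast)$ and apply Theorem 2.3.

Let $Y$ be a resolution of the Zariski closure of $f(\mathbb C)$ in $M$ over $k$. Define $\mathcal T$ and $I_Z$ by Lemma 2.1 with $t=0$, and put $q=\dim I_Y\le\dim Y$. Let $\mathcal H\subset\mathcal T$ consist of the derivations that kill $k(Y)$. Let $F'\supset k(Y)$ be the subfield killed by $\mathcal H$. Put
$$\Sigma=\{\theta b:\theta\in\mathcal H\}\subset F^s .$$
Differentiating the equations of $X_b$ shows that $\Sigma$ consists of tuples of forms vanishing at $x$.

Choose $y_1,\dots,y_q\in k(Y)$ and $\tau_1,\dots,\tau_q\in\mathcal T$ dual to the $dy_a$. For $\theta\in\mathcal H$, the bracket $[\theta,\tau_a]\in\mathcal T$ kills all the $y$'s, so it belongs to $\mathcal H$. Hence the $\tau_a$ preserve $F'$. For every model $Z'\to Y$ of $F'$, the space $I_{Z'}$ therefore has dimension $q$ and is defined over $F'$.

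We claim that
$$\dim F^s/\Sigma\le q-1,\qquad\deg F^s/\Sigma\le\deg I_{Z'}.\tag{5}$$
Take a model $Z\to Z'$ of $F$ whose function field contains $b$. The map $db\colon I_Z\to F^s$ is regular, and it is surjective because $\delta_i\in\mathcal T$. Let $S$ be its kernel. Since $\mu_{\min}(I_Z)\ge0$, the quotient $I_Z/S$ has degree $0$. So it is the trivial bundle, and $\mu_{\min}(S)\ge0$.

The image $S'$ of $S$ in $I_{Z'}$ thus has nonnegative degree. It is nonzero, because it contains $\partial$. Finally, $F^s/\Sigma\to I_{Z'}/S'$ is a regular bijection. This proves (5).

**Assertion 3.** A subspace of dimension $q$ of $T_{\mathbb P^N}$ has degree at most $q+1$, by the Euler sequence. So (5) gives $\deg F^s/\Sigma\le q+1$.

On the other hand, evaluation at $x$ maps $F^s/\Sigma$ onto $\bigoplus\mathcal O(d_i)$. The bundle of forms vanishing at a point becomes globally generated after twisting by $\mathcal O(1)$. So the kernel of evaluation has slopes at least $-1$, and its rank is at most $q-1-c$. Thus
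$$\sum d_i-(q-1-c)\le q+1,\qquad\text{that is,}\qquad\sum(d_i+1)\le2q .$$
The closure over $k$ of a uniruled subvariety of $M$ is uniruled. So if $f$ lies in one, then $q\le\dim Y\le m$. This proves assertion 3.

**Assertions 1 and 2.** We may assume that $Y$ is not uniruled. Apply Lemma 2.2 to $F'$. For every $\eta>0$, it gives a model $Z'$ of $F'$ with $\Omega_Y\subset\Omega_{Z'}^{>-\eta}$. Then $\Omega_{Z'}^{>-\eta}$ maps onto $I_{Z'}^*$, so $\deg I_{Z'}<q\eta$. By (5), $\Sigma$ has degree $0$. It is therefore defined over $F_0$.

Let $\Gamma$ be the Zariski closure of $x$ over $F_0$, and let $h_\Gamma$ be its Hilbert function. It is geometrically integral, and it has positive dimension $a$ because $\deg H=1$. It is not uniruled, since it passes through the generic point of $Y$. The forms in $\Sigma$ vanish on $\Gamma$, so (5) gives
$$\sum h_\Gamma(d_i)\le n-1 .$$
A general projection of $\Gamma$ is a non-uniruled hypersurface in $\mathbb P^{a+1}$, and so has degree at least $a+2$. Comparing with a plane cubic or a quartic surface, we find
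$$h_\Gamma(d)\ge3d\ \text{ if }a=1,\qquad h_\Gamma(d)\ge2d^2+2\ge3d\ \text{ if }a\ge2 .$$
This proves assertion 1.

Under the hypothesis of assertion 2, $\Gamma$ must be a curve. If it has genus one, then $Y_b$ is covered by elliptic curves. It remains to exclude genus at least two. Replace $\Gamma$ by its normalization.

The regular derivation $\partial$ preserves $F_0$. The local lifts of $\partial|_{F_0}$ to $\Gamma$ form a torsor $\mathbb T$ under $T_\Gamma$, and $\partial$ defines an $F$-point of $\mathbb T$. Since $\partial$ is regular, regular functions on $\mathbb T$ take small values at this point.

Suppose that the torsor is nontrivial. Then $\mathbb T$ is affine, because a nonsplit extension of an ample line bundle by $\mathcal O$ on a curve is ample. So $x$ would be small, which is false.

Hence $\mathbb T$ is the total space of $T_\Gamma$. This bundle has negative degree, so our regular point lies on the zero section. Thus $\partial$ preserves $\mathcal O_\Gamma$. By the classical theorem of Poincaré on equations without movable singularities [Bui], the function field of such a curve over $\overline{F_0}$ is generated by $\overline{F_0}$ and constants. But the constants of $F$ are small, so the constants of $\overline{F_0}(x)$ are algebraic over $F_0$. This is a contradiction. ∎

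## 3. On two auxiliary estimates

### 3.1. Demailly's inequality

The next statement is a variant of the theorem of [Dem], and it uses Demailly's averaging over the orders of jets. The jets of our curve need not be generic, so we give a direct proof.

Let $F$ have a height and a regular derivation $\partial$, and let $x\in\mathbb P^N(F)$, for any $N$. By regularity, the $j$-jet of $x$ extends to a morphism from an open model to the jet space $J_j\mathbb P^N$. Let $\mathcal F_j$ be the pullback of the cotangent bundle of $J_j\mathbb P^N$. Let $\mathcal C_j$ be the kernel of $\mathcal F_j\to\Omega_F$, and put $\mathcal G_j=\mathcal F_j/\mathcal C_j$.

**Proposition 3.1.** $\limsup_{j\to\infty}\frac1j\deg\mathcal G_j\le0$.

*Proof.* Put $h=\deg\mathcal O(1)$. Since $\mathcal F_j/\mathcal F_{j-1}=\Omega_{\mathbb P^N}$, we have $\deg\mathcal F_j=-(j+1)(N+1)h$.

Let $X=(X_0,\dots,X_N)$ be a representative of $x$ multiplied by a differential indeterminate. Then $\mathcal C_j$ pulls back to the conormal space of the Zariski closure $\mathcal V_j$ of the $j$-jet of $X$.

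Order the variables $X_i^{(j)}$ by $j$, then by $i$, and filter $\mathcal C_j$ by the largest differential that occurs. This filtration is defined over $F$. Its nonzero graded pieces are lines $L_{i,j}$, with regular injections
$$L_{i,j}\to L_{i,j+1}\to\mathcal O(-1),$$
the first induced by $\partial$. So there are a set $S$ of indices and an integer $j_0$ such that, for $j\ge j_0$, the line $L_{i,j}$ is nonzero exactly when $i\in S$. Its degree increases with $j$ to a limit $\lambda_i\le0$. We must show that
$$\sum_{i\in S}\lambda_i+(N+1)h\ge0 .$$

*An inequality for leading terms.* Let $\Phi\neq0$ be a homogeneous polynomial of degree $e$ in the variables of order at most $j$. Its initial form along $\mathcal V_j$ is a section of a symmetric power of the conormal bundle. Its leading monomial for our filtration, with exponents $l_{i,j'}$, is a nonzero regular section of $\bigotimes L_{i,j'}^{l_{i,j'}}\otimes\mathcal O(e)$ on a $\mathbb G_a^j$-torsor over an open model. This torsor parametrizes the jets of the scaling factor. A nonzero coefficient of top degree in the fibre variables is a section on the open model itself. Hence
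$$\sum l_{i,j'}\deg L_{i,j'}+eh\ge0 .$$
All the $\deg L_{i,j'}$ are at most $\lambda_i\le0$. So it suffices to find $\Phi$ for which each sum $\sum_{j'}l_{i,j'}$, $i\in S$, is at least nearly $e/(N+1)$.

*Coordinates.* For $i\in S$, choose a homogeneous polynomial $P_i$ vanishing at $X$, with largest variable $X_i^{(j_0)}$, whose derivative in that variable is nonzero at $X$. Let $\sigma$ be the product of these derivatives.

Give weight $0$ to the $N_0$ variables of order at most $j_0$, and weight $j$ to $X_i^{(j_0+j)}$. After inverting $\sigma$, we may use as variables of weight $j\ge1$ the $\partial^jP_i$ for $i\in S$, and the $X_i^{(j_0+j)}$ for $i\notin S$. The former are normal coordinates adapted to the filtration.

In the new variables, $\partial$ raises the weight by at most one. It raises the degree of the coefficients, as polynomials in $1/\sigma$ and the variables of weight $0$, by at most a constant. So if a polynomial has weight and degree at most $\mu$ in the old variables, it has weight at most $\mu$ in the new ones. Its coefficients then lie in a fixed space of dimension at most $(C\mu)^{N_0}$.

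*Counting.* Use the weights $1,\dots,r$, and put $\nu=(N+1)r+1$. Let $\mathcal M$ be the set of monomials of weight at most $\mu$ in the variables of positive weight. As $\mu\to\infty$, the degree of a random element of $\mathcal M$ in the $i$-th row of variables is distributed like
$$\frac\mu E\sum_{j\le r}\frac{E_{i,j}}j .$$
Here the $E_{i,j}$ are among $\nu$ independent exponential variables, whose sum is $E$. The mean of this degree is $\bar l=\mu H_r/\nu$, where $H_r=\sum_{j\le r}1/j$.

Fix $0<\varepsilon<1/2$. For every positive integer $a$, Markov's inequality gives
$$\Pr\Bigl[\sum_jE_{i,j}/j<(1-\varepsilon)H_r\Bigr]\le\exp\bigl(a(1-\varepsilon)H_r\bigr)\binom{r+a}{a}^{-1}=O(r^{-\varepsilon a}).$$
The event $E>(1+\varepsilon)\nu$ has exponentially small probability. Call a monomial *bad* if some row has degree less than $(1-2\varepsilon)\bar l$. The proportion of bad monomials is then $O(r^{-N_0-1})$.

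Again by Markov's inequality, a proportion at least $\varepsilon/3$ of $\mathcal M$ has total degree at most $(1+\varepsilon)(N+1)\bar l$. Take these monomials in the old variables, and multiply them by the monomials of degree at most $\varepsilon\bar l$ in the variables of weight $0$. They span a space of dimension at least
$$\tfrac\varepsilon3\,|\mathcal M|\,(\varepsilon\bar l)^{N_0}/N_0!\,.$$
Requiring that no bad monomial in the new variables occur imposes $O(r^{-N_0-1})\,|\mathcal M|\,\mu^{N_0}$ linear conditions. Since $\mu/\bar l=O(r)$, there is a nonzero solution when $r$, and then $\mu$, are large. We may replace it by one of its homogeneous components.

For this $\Phi$, the inequality for leading terms gives
$$(1-2\varepsilon)\sum_{i\in S}\lambda_i+(1+2\varepsilon)(N+1)h\ge0 .$$
Let $\varepsilon\to0$. ∎

### 3.2. Lifting holomorphic maps

The elimination below is that of Collins [Col]. We combine it with Landau's inequality: a holomorphic function $\varphi$ on a ball of radius $r$ that omits $0$ and $1$ satisfies, on the ball of half the radius,
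$$|d\varphi|\le\frac Cr\,|\varphi|\,\bigl(1+\bigl|\log|\varphi|\bigr|\bigr).\tag{6}$$

Call a holomorphic map *pure* for a set of polynomials if each of them, along the map, vanishes either identically or nowhere.

**Lemma 3.2.** *Let $\mathcal P$ be a finite set of polynomials in $(y,X)$, where $X$ is a single variable. There is a finite set $\mathcal P'$ of polynomials in $y$, containing their coefficients, whose number and degrees are polynomially bounded in those of $\mathcal P$, with the following properties. Let $y(t)$ be pure for $\mathcal P'$ on a simply connected domain.*

1. *The roots of the nonzero polynomials $P(y(t),\cdot)$, $P\in\mathcal P$, are holomorphic functions with disjoint graphs.*
2. *If the domain is a ball, there is a lift $(y(t),X(t))$, pure for $\mathcal P$, with any prescribed value at the centre. It is defined on a concentric ball that is smaller by an absolute factor $\kappa$.*

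*Proof.* Let $\mathcal P'$ consist of the coefficients of the members of $\mathcal P$ and of their pairwise products, together with the principal subresultants of each truncation of these with its derivative. Along a pure map, each product then has constant degree and a constant number of distinct roots. This gives the first assertion.

Let $r_i(t)$ be the roots, and let $X_0$ be the prescribed value. If $X_0$ is a root, follow that root. If there is at most one root, keep the difference with it constant.

Otherwise, let $r_1(0)$ be the root nearest to $X_0$. For $i\neq1$ put
$$\zeta_i=\frac{r_i(0)-r_1(0)}{X_0-r_1(0)},\qquad\text{so that }|\zeta_i-1|\ge1 .$$
Number the roots so that $\bigl|\log|\zeta_2|\bigr|$ is minimal, and set $X=r_1+(r_2-r_1)/\zeta_2$. This function avoids $r_1$ and $r_2$.

For $i\ge3$, the function $\varphi_i=(r_i-r_1)/(r_2-r_1)$ omits $0$ and $1$, and $\bigl|\log|\varphi_i(0)|\bigr|\le2\bigl|\log|\zeta_i|\bigr|$. Suppose that $X(t)=r_i(t)$ in the smaller ball. Then $\varphi_i(0)/\varphi_i(t)=\zeta_i$. By (6), some logarithm $\lambda$ of $\zeta_i$ satisfies $|\lambda|\le C\kappa(1+2|\lambda|)$. For small $\kappa$, this contradicts $|\zeta_i-1|\ge1$. ∎
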